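# Typical saddle-node bifurcations under quasiperiodic forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study saddle-node bifurcations of concave monotone interval maps forced by a Diophantine rotation of $\mathbb T^d$. With no large parameter, we prove that a typical non-smooth bifurcation is robust and has the minimality, dimensions and scaling laws asked for by Herman, Ding–Grebogi–Ott and Haro–de la Llave. We also determine when non-smooth bifurcations are the rule. For almost every frequency and every integer $r\ge2$, they contain an open and dense set of $C^r$ families if and only if $r\le 2d$.

## 1. Introduction

### Setting

Throughout, $\omega\in\mathbb T^d$ is Diophantine: $\|k\cdot\omega\|\ge c|k|^{-\tau}$ for $k\in\mathbb Z^d\setminus\{0\}$. Here $\|\cdot\|$ is the distance to $\mathbb Z$ and $|k|$ is the maximum norm. We write $\|\cdot\|_r$ for the $C^r$ norm and $f'$ for $\partial_xf$.

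For an integer $r\ge2$, let $\mathcal F^r$ be the set of $f\in C^r(\mathbb T^d\times[0,1],\mathbb R)$ with
$$f'>0,\qquad f''<0,\qquad f(\theta,0)<0,\qquad f(\theta,1)<1 .$$
Let $\Lambda$ be the maximal invariant subset of $\mathbb T^d\times[0,1]$ for $(\theta,x)\mapsto(\theta+\omega,f(\theta,x))$. If nonempty, it is the region between two invariant graphs $\phi^-\le\phi^+$. Put
$$\Delta=\phi^+-\phi^-,\qquad \lambda^\pm=\int\log f'(\theta,\phi^\pm(\theta))\,d\theta .$$

Let $\mathcal S^r$ be the space of continuous paths $(f^\beta)_{\beta\in[0,1]}$ in $\mathcal F^r$ such that:

- $\partial_\beta f^\beta$ and $\partial_\beta(f^\beta)'$ are continuous, and $\partial_\beta f^\beta<0$;
- $f^0$ has two disjoint continuous invariant graphs, and $f^1$ has $\Lambda=\emptyset$.

The metric is $\sup_\beta(\|f^\beta-g^\beta\|_r+\|\partial_\beta(f^\beta-g^\beta)\|_0)$.

This is the standard saddle-node setting [AJ, FGJ]. The two graphs collide at a unique parameter $\beta_c$, in one of two ways. In a *smooth* bifurcation, $\Delta=0$ a.e. and $\lambda^\pm=0$. In a *non-smooth* bifurcation, $\Delta>0$ a.e. although $\inf\Delta=0$, and $\phi^+$ is a strange non-chaotic attractor. Let $\mathcal N\subset\mathcal S^2$ be the set of families with a non-smooth bifurcation.

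### Previous results

Non-smooth examples go back to Millionščikov, Vinograd and Herman [H]. Building on Bjerklöv [B] and Jäger [J], Fuhrmann [F] proved that $\mathcal N$ has nonempty interior. He listed three further problems.

1. *Is $\Lambda$ minimal at $\beta_c$?* This is Herman's question [H, §4.14]. The answer is yes for a class of Schrödinger cocycles at large coupling [B] and for Fuhrmann's families [FGJ].
2. *What is the dimension of the attractor?* For $d=1$, Ding, Grebogi and Ott [DGO] conjectured box dimension 2 and information dimension 1. For Fuhrmann's families, the box dimension is $d+1$ and the Hausdorff dimension is $d$ [FGJ].
3. *How fast do the graphs collide?* Haro and de la Llave [HL] observed numerically a linear law for the distance and a power law for the exponent. The linear law was proved for a special cocycle in [BS]. Both laws were proved for the cocycles of [B] in [T, FT].

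These results start from a large parameter and an explicitly given critical region. They do not describe the rest of $\mathcal N$, or say how large $\mathcal N$ is. Subharmonicity, the usual non-perturbative tool for analytic linear cocycles, is not available here. Even for smooth linear cocycles, positivity of the exponent is not an open condition [WY].

### New results

Let $e_1=1,e_2,e_3,\dots$ be the real Fourier basis $\cos2\pi k\cdot\theta$, $\sin2\pi k\cdot\theta$, ordered by increasing $|k|$. Given $r$, define a random $C^r$ function
$$W_X=\sum_j X_j\,j^{-r-2}e_j,\qquad X_j\text{ independent and uniform in }[-1,1].$$
In §3 we define an open set $\mathcal R\subset\mathcal S^2$.

**Theorem A (typical non-smooth bifurcations are robust).** *We have $\mathcal R\subset\mathcal N$. Moreover:*

1. *For every $r\ge2$, the set $\mathcal R\cap\mathcal S^r$ is dense in $\mathcal N\cap\mathcal S^r$ in the topology of $\mathcal S^r$.*
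2. *For $r\ge3$, every $(f^\beta)\in\mathcal S^r$ and every $t>0$, the family $(f^\beta+tW_X)$ lies in $\mathcal N\setminus\mathcal R$ with probability zero.*

In particular, the type of the bifurcation is locally constant on an open and dense subset of every $\mathcal S^r$.

**Theorem B (their structure).** *For every family in $\mathcal R$, the following hold, with (1)–(3) referring to $\beta=\beta_c$.*

1. *There is a sink-source orbit, that is, an orbit whose fibre derivative grows exponentially in both time directions.*
2. *$\Lambda$ is minimal. In particular it is the closure of each of the graphs $\phi^\pm$.*
3. *The graphs $\phi^\pm$ have Hausdorff dimension $d$ and box dimension $d+1$.*
4. *As $\varepsilon=\beta_c-\beta\downarrow0$, the ratio $\min_\theta\Delta_\beta(\theta)/\varepsilon$ has a finite positive limit.*
5. *The difference $\lambda^+_{\beta_c}-\lambda^+_\beta$ is $\asymp\varepsilon^{1/2}$ if $d=1$, is $\asymp\varepsilon\log(1/\varepsilon)$ if $d=2$, and is $O(\varepsilon)$ if $d\ge3$.*

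**Theorem C (the sharp regularity threshold).**

1. *If $\liminf_{|k|\to\infty}|k|^{r/2}(\log|k|)\,\|k\cdot\omega\|=0$, then $\mathcal R\cap\mathcal S^r$ is open and dense in $\mathcal S^r$.*
2. *If $r>2\tau$, then smooth bifurcations have nonempty interior in $\mathcal S^r$.*

*Hence, for almost every $\omega$, non-smooth bifurcations contain an open and dense subset of $\mathcal S^r$ if $2\le r\le2d$, and are not dense if $r>2d$.*

For the last sentence, note that almost every $\omega$ is Diophantine with $\tau=d+\frac14$. By the Khintchine–Groshev theorem, almost every $\omega$ also satisfies $\|k\cdot\omega\|<|k|^{-d}/(\log|k|\log\log|k|)$ infinitely often. By Dirichlet's theorem, (1) applies to every Diophantine $\omega$ when $r<2d$.

Thus in the $C^2$ topology of [F], non-smooth bifurcation is the generic case, even under arbitrarily weak forcing. This holds for almost every frequency if $d=1$, and for every Diophantine frequency if $d\ge2$. Section 7 gives the corresponding result for Schrödinger operators.

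The theorems concern typical families and do not decide whether a given explicit family lies in $\mathcal R$. Theorem C leaves some borderline cases open, such as $d=1$, $r=2$ with $\omega$ badly approximable. Theorems A and B cover these cases.

### Method

The critical level is a concave functional of the map. After a random perturbation it has a quadratic lower bound, which produces a probability measure on $\mathbb T^d$. Non-smoothness forces a definite part of this measure into one very small ball. That ball is a non-degenerate critical region, and a multiscale induction can start from it.

The use of convexity is inspired by Mañé [M] and by prevalence results in ergodic optimization [BZ, Mo]. Nested critical regions come from [B, F]. Lemma 3 is a nonlinear relative of the avalanche principle [GS], and Lemma 8 adapts an idea from transport bounds [JM]. The last step of the minimality proof follows [FGJ]. The threshold $2d$ parallels the one for Lagrangian tori [CW].

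## 2. Margins and gaps

In §§2–4 we work in an open set
$$\mathcal K=\{f\in\mathcal F^2:\|f\|_2<K_0,\ f'>1/K_0,\ f''<-1/K_0\},$$
with $K_0$ arbitrary. Positive constants $c,C$ depend only on $K_0$, $\omega$ and the smoothness indices. Write $\theta_n=\theta+n\omega$ and $f_n=f(\theta_n,\cdot)$. The Diophantine condition gives
$$|\theta_n-\theta_k|\ge c|n-k|^{-\tau}\qquad(n\ne k).\tag{1}$$
It also gives $\sigma>0$ such that any $N$ consecutive points $\theta_n$ are $CN^{-\sigma}$-dense.

Let $S_n(x,y)=\int_0^1f_n'(x+t(y-x))\,dt$ be the secant slope. Then
$$c\le S_n\le C,\qquad -C\le\partial_x\log S_n,\ \partial_y\log S_n\le-c.\tag{2}$$

A *window* is a base point $\theta$ together with an integer interval $I=[n_0,n_1]$, finite unless stated otherwise. Its length is $|I|=n_1-n_0$. Its *phases* are the $\theta_n$ with $n_0\le n<n_1$. It *avoids* a set if no phase lies in that set.

A sequence $z\in[0,1]^I$ has *margin* $\eta$ if $f_n(z_n)-z_{n+1}\ge\eta$ for $n_0\le n<n_1$. Let $\mathcal M(f)$ be the largest margin of a sequence indexed by $\mathbb Z$. The maximum exists by compactness. It does not depend on $\theta$, because the set of $\theta$ admitting a given margin is closed and rotation invariant.

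The functional $\mathcal M$ is monotone and $\mathcal M(f+t)=\mathcal M(f)+t$, so it is 1-Lipschitz in $C^0$. Taking convex combinations of sequences shows that
$$W\mapsto\mathcal M(f+W)\ \text{ is concave on } C(\mathbb T^d).$$
We call $f$ *critical* if $\mathcal M(f)=0$.

Assume $\mathcal M(f)\ge0$. On a window $I$, let $u^I$ be the orbit with $u^I_{n_0}=1$, and $v^I$ the orbit with $v^I_{n_1}=0$. By monotonicity and the boundary conditions, both exist in $[0,1]$, and every sequence of margin $0$ lies between them. Enlarging $I$ decreases $u^I$ and increases $v^I$, so infinite windows are defined by limits. Then $u_n^{\mathbb Z}=\phi^+(\theta_n)$ and $v_n^{\mathbb Z}=\phi^-(\theta_n)$. In particular $\Lambda\neq\emptyset$ if and only if $\mathcal M(f)\ge0$. Put
$$\Delta^I_n=u^I_n-v^I_n,\qquad \delta(I)=\min_{n\in I}\Delta_n^I,\qquad T(I)=\sum_{n_0\le n<n_1}\Delta^I_n,\qquad G_m(\theta)=\Delta_0^{[-m,m]}.$$
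Full orbits lie in $(0,1)$, so $\delta(I)>0$ for finite $I$. The functions $G_m$ are $C^2$ and decrease to $\Delta$.

**Lemma 1.** *(a) If $x\le y$ are orbits on $I$ and $0\le t\le1$, then $(1-t)x+ty$ has margin $ct(1-t)\min(y-x)^2$.*

*(b) If $I$ carries a sequence of margin $\eta\in(0,\frac12]$, then*
$$\delta(I)\ge c\eta,\qquad T(I)\ge c\sqrt\eta\,|I|-C\log(1/\eta).$$

*Proof.* Part (a) is uniform concavity. For (b), let $z$ be the sequence, $p=u^I-z$ and $q=z-v^I$. Then
$$p_{n+1}\ge S_n(z_n,u_n^I)p_n+\eta,\qquad 0\le q_{n+1}\le S_n(v_n^I,z_n)q_n-\eta .$$
So $p_n\ge\eta$ for $n>n_0$ and $q_n\ge c\eta$ for $n<n_1$, which gives the first bound. For $n_0<n<n_1-1$, (2) gives
$$\log\frac{p_{n+1}}{q_{n+1}}-\log\frac{p_n}{q_n}\ \ge\ \frac{c\eta}{\Delta^I_n}-C\Delta_n^I\ \ge\ c\sqrt\eta-C\Delta^I_n .$$
Summing gives the second bound. ∎

**Lemma 2.** *Let $I=[n_0,n_1]$ have $\Delta^I>0$. In (a)–(c) it may be infinite.*

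*(a) If $J=[k,l]\subset I$, then $\sum_{k\le j<l}\Delta^I_j\ge T(J)-C\log\frac1{\Delta^I_k\Delta^I_l}$.*

*(b) If $J=[k,n_1]\subset I$ and $n\in J$, then*
$$u_n^J-u_n^I=\Delta_n^J-\Delta_n^I\le\frac{\Delta^I_n}{\Delta^I_k}\exp\Big(-c\sum_{k\le j<n}\Delta^J_j\Big).$$

*(c) If $[k,n]\subset I$, then $\prod_{k\le j<n}f_j'(u^I_j)\le(\Delta^I_k)^{-1}\exp\big(-c\sum_{k\le j<n}\Delta_j^I\big)$.*

*(d) If $n_0\le k<n_1$, then $\delta(I)\ge c\,\Delta^I_k\min\{\delta([n_0,k]),\delta([k+1,n_1])\}$.*

*Parts (b) and (c) have mirror versions, with time reversed, $-v$ in place of $u$, and $1/f_j'(v_j^I)$ in place of $f_j'(u_j^I)$.*

*Proof.* Let $z<x<y$ be orbits. By (2), one step of the dynamics multiplies
$$\frac{y-x}{x-z},\qquad\frac{y-z}{x-z},\qquad\frac{y-x}{y-z}$$
by at most $e^{-c(y-z)}$, $e^{-c(y-x)}$ and $e^{-c(x-z)}$, respectively.

The first ratio, for $(z,x,y)=(v^I,u^I,u^J)$, gives (b). For the mirror version use its reciprocal with $(v^J,v^I,u^I)$.

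The second ratio for $(v^I,u^I,u^J)$ is at least 1, so $\sum(u_j^J-u_j^I)\le C\log(1/\Delta_k^I)$. The third ratio for $(v^J,v^I,u^I)$ gives $\sum(v_j^I-v_j^J)\le C\log(1/\Delta_l^I)$. Together these prove (a).

Part (c) and its mirror version follow from
$$f_j'(u_j^I)e^{c\Delta^I_j}\le\Delta^I_{j+1}/\Delta^I_j\le f_j'(v_j^I)e^{-c\Delta^I_j}.$$

Finally, (b) and its mirror version give $\Delta^I_n\ge\frac12\Delta^I_k\Delta^J_n$. Since $\Delta^I_{k+1}\ge c\Delta^I_k$, this gives (d). ∎

**Lemma 3 (gluing).** *There is a constant $C_1$ with the following property. Let $L\ge1$ and $0<\epsilon\le\frac12$. Suppose that every subwindow of $I$ of length at most $2L$ has $\delta\ge\epsilon$, and that every subwindow of length $L$ contains a window with $T\ge C_1\log(1/\epsilon)$. Then $\delta(I)\ge\epsilon/2$.*

*Proof.* Let $I_n=I\cap[n-L,n+L]$. We show by induction on $n$ that $u_n^{I_n}-u_n^I\le\epsilon/4$. This is trivial if $n-L\le n_0$.

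Otherwise put $k=n-L$. The induction hypothesis gives $\Delta_k^{[n_0,n]}\ge\Delta_k^{I_k}-\epsilon/4\ge\epsilon/2$. Lemma 2(a) gives $T([k,n])\ge(C_1-C)\log(1/\epsilon)$. By Lemma 2(b),
$$u_n^{I_n}-u_n^I\le2\epsilon^{-1}e^{-cT([k,n])}\le\epsilon/4$$
if $C_1$ is large. Symmetrically $v_n^I-v_n^{I_n}\le\epsilon/4$. Hence $\Delta^I_n\ge\Delta_n^{I_n}-\epsilon/2$. ∎

Let $\nu^\pm$ be the lifts of Lebesgue measure to the graphs $\phi^\pm$. The next facts are standard.

**Lemma 4.** *(a) The following are equivalent: $\mathcal M(f)>0$; $\inf\Delta>0$; there are two disjoint continuous invariant graphs.*

*(b) The only ergodic measures on $\Lambda$ are $\nu^\pm$.*

*(c) If $\int\Delta>0$, then $\lambda^+<0<\lambda^-$, and for a.e. $\theta$ we have $\Delta(\theta)>0$ and $\frac1n\log\Delta(\theta_n)\to0$.*

*Proof.* (a) Use Lemma 1. If $\inf\Delta>0$, Lemma 2(b) shows that $\phi^\pm$ are uniform limits of continuous functions.

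(b) On the invariant set $\{\phi^-<x<\phi^+\}$, the function $(\phi^+-x)/(x-\phi^-)$ strictly decreases along orbits. So this set is null for every invariant probability measure.

(c) The set $\{\Delta>0\}$ is invariant, so it has full measure. The signs follow from Lemma 2(c) and Birkhoff's theorem. The function $\log(\Delta(\theta_1)/\Delta(\theta))$ is bounded, and its mean is zero by Poincaré recurrence. Birkhoff's theorem gives the last claim. ∎

Along a family, $\beta\mapsto\mathcal M(f^\beta)$ is Lipschitz and strictly decreasing, and $\beta_c$ is its zero. So the critical map $f^{\beta_c}$ depends continuously on the family. Conversely, any critical $g$ near $f^{\beta_c}$ is the critical map of the nearby family $f^\beta+(g-f^{\beta_c})$. It therefore suffices to prove openness and density statements for critical maps.

## 3. A criterion at one scale

**Definition.** A critical map is *tame* if there are $\theta^*\in\mathbb T^d$ and $\gamma,K>0$ such that:

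- **(T1)** If $0<\rho\le\frac12$ and all phases of $I$ are at distance at least $\rho$ from $\theta^*$, then $\delta(I)\ge\rho^K$ and $T(I)\ge\gamma|I|-K\log(1/\rho)$.
- **(T2)** For all large $m$, we have $D^2G_m\ge\gamma$ on the ball $B(\theta^*,m^{-K})$.

It is *robustly tame* if all critical maps in a $C^2$ neighbourhood of it are tame. The set $\mathcal R$ consists of the families whose critical map is robustly tame. It is open.

Fix an integer $s\ge2$. We use two properties of a map $g$.

- $V(N,A)$: every window of length $N$ contains a window with $T\ge A\log N$.
- $Q(N)$: there is a probability measure $\mu$ on $\mathbb T^d$ such that $\mathcal M(g+W)\ge\mathcal M(g)+\mu(W)-N\|W\|_s^2$ for all smooth $W$.

Proposition 6 will show that together they imply robust tameness. First we need control of second derivatives.

### Second derivatives

Fix a critical $f$ and a unit vector $\mathbf e\in\mathbb R^d$. Let $F(\theta,x)$ be a continuous field of quadratic forms on $\mathbb R^{d+1}$. Along an orbit $x$ consider
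$$\xi_{n+1}=f_n'(x_n)\xi_n+\partial_{\mathbf e}f(\theta_n,x_n),\qquad \zeta_{n+1}=f_n'(x_n)\zeta_n+F(\theta_n,x_n)[\mathbf e,\xi_n].$$
Solve these forward along $u^{[-m,0]}$ with zero data at time $-m$, and backward along $v^{[0,m]}$ with zero data at time $m$. Let $H_m(\theta)[F]$ be the first value of $\zeta_0$ minus the second.

The chain rule gives $\partial_{\mathbf e}^2G_m=H_m[D^2f]$. The functional $H_m$ is linear and positive, so
$$|H_m[F]|\le\|F\|_0\,H_m[\mathrm{Id}].\tag{3}$$

Call $D\subset\mathbb T^d$ an *$(\ell,b)$-core* if every window avoiding $D$ has $\delta\ge\ell^{-b}$, and has $T\ge\sqrt\ell$ when its length is $\ell$.

**Lemma 5.** *Let $D$ be an $(\ell,b)$-core, with $\ell$ large in terms of $b$, and put $P=\ell^{b+1}$. Suppose $4\ell\le m\le\tilde m$ and $\theta_n,\tilde\theta_n\notin D$ for $0<|n|\le\tilde m$. With $\epsilon=|\theta-\tilde\theta|+e^{-c\sqrt\ell}$,*
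$$|H_m(\theta)[F]|\le CP^3\|F\|_0,\qquad|H_m(\theta)[F]-H_{\tilde m}(\tilde\theta)[F]|\le CP^5\epsilon\,\|F\|_{\rm Lip}.$$
*Here the Lipschitz norm includes the supremum norm.*

*Proof.* Let $x,\tilde x$ be the two upper orbits. Lemma 2(a),(c) give
$$\prod_{k\le j<n}f_j'(x_j)\le\ell^b\exp\big(-c\sqrt\ell\,\lfloor(n-k)/\ell\rfloor\big),$$
and the same holds along $\tilde x$. Hence $|\xi_n|\le CP$ and $|\zeta_n|\le CP^3\|F\|_0$. Also, if $E\ge0$ and $y_{j+1}\le f_j'(x_j)y_j+E$ for $n-\ell\le j<n$, then
$$y_n\le P\big(e^{-c\sqrt\ell}|y_{n-\ell}|+E\big).\tag{4}$$
We apply (4) three times.

- By concavity it applies to $\tilde x-x$ with $E=C\epsilon$. Exchanging the two orbits, we get $|\tilde x_n-x_n|\le CP\epsilon$ on $[-2\ell,0]$.
- It then applies to $\pm(\tilde\xi-\xi)$ with $E=CP^2\epsilon$. So $|\tilde\xi_n-\xi_n|\le CP^3\epsilon$ on $[-\ell,0]$.
- It then applies to $\pm(\tilde\zeta-\zeta)$ with $E=CP^4\epsilon\|F\|_{\rm Lip}$. So $|\tilde\zeta_0-\zeta_0|\le CP^5\epsilon\|F\|_{\rm Lip}$.

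The lower orbits are treated in the same way, backward on $[1,m]$ and $[1,\tilde m]$. The last step, from time 1 to time 0, only changes the constants. ∎

### The criterion

**Proposition 6.** *There are $A$ and $N_0$, depending only on $K_0,\omega,s$, with the following property. If $N\ge N_0$ and a critical $g\in\mathcal K$ satisfies $\|g\|_3\le N$, $V(N,A)$ and $Q(N)$, then $g$ is robustly tame.*

*Proof.* Fix the exponents
$$a_0=\tau+1,\quad b_0=2sa_0+1,\quad a=6(b_0+1),\quad b_1=2sa+1,\quad b=2b_1+1 .$$
Then $a>4\tau$ and $b\ge4a+b_0+1$. We take $A$ large, and then $N_0$ large. Put $\ell=N^4$, $h=\ell^{-a}$ and $\kappa=\ell^{-b_0}$. Balls are closed, and $2D$ is the concentric double of a ball $D$. Steps 1–3 concern $g$.

**Step 1: a small ball of large mass.** Suppose $W$ vanishes at all phases of a window $I$. For any real $t$, a sequence of margin $\mathcal M(g+tW)$ for $g+tW$ has the same margin for $g$ on $I$. Optimizing $Q(N)$ over $t$ and using Lemma 1(b), we get
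$$\delta(I)\ge\frac{c\,\mu(W)^2}{N\|W\|_s^2}.\tag{5}$$

Since $\inf\Delta=0$, Lemma 3 and $V(N,A)$ give a window $I_0$ of length at most $2N$ with
$$\delta(I_0)<N^{-A/C_1}.\tag{6}$$
Choose $W\ge0$ that vanishes at its phases, equals 1 outside their $h/2$-neighbourhood, and has $\|W\|_s\le Ch^{-s}$. For large $A$, (5) and (6) give $\mu(W)\le\frac12$. So some phase $\vartheta_0$ of $I_0$ satisfies
$$\mu(B(\vartheta_0,h/2))\ge\frac1{4N}.$$

**Step 2: two cores.** Let $D_0=B(\vartheta_0,h)$ and $D^*=B(\vartheta_0,\ell^{-a_0})$. For either ball, apply (5) to a nonnegative bump function supported in it and equal to 1 on the ball of half the radius. Since $cN^{-3}\ge\ell^{-1}$, windows avoiding $D_0$ have $\delta\ge\ell^{-b_1}$, and windows avoiding $D^*$ have $\delta\ge\ell^{-b_0}$.

Split a window of length $\ell$ avoiding $D_0$ into $N^3$ blocks of length $N$. By $V(N,A)$ and Lemma 2(a), each block contributes at least $A\log N-Cb_1\log\ell\ge2$ to $T$. So $T\ge2\ell^{3/4}$. Thus $D_0$ is an $(\ell,b_1)$-core and $D^*$ is an $(\ell,b_0)$-core.

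**Step 3: convexity.** Let $m=6\ell$. If $\theta\in D^*$, then (1) gives $\theta_n\notin D^*$ for $0<|n|\le m$. The window $[-m,m]$ based at $\vartheta_0$ contains $I_0$. So Lemma 2(d) and (6) give
$$G_m(\vartheta_0)\le C\ell^{b_0}N^{-A/C_1}\le\kappa h^2/4 .$$

Let $\chi$ be the bump function of $D^*$, and let $\bar\theta$ be the barycentre of $\chi\mu$ in local coordinates. For $\theta\in D^*$, the function $W(\cdot)=\chi(\cdot)\langle\mathbf e,\cdot-\theta\rangle$ vanishes at every phase of the window $[-m,m]$ based at $\theta$. Also $\mu(W)=\mu(\chi)\langle\mathbf e,\bar\theta-\theta\rangle$. Maximizing (5) over $\mathbf e$ gives
$$G_m(\theta)\ge cN^{-3}\ell^{-2sa_0}|\theta-\bar\theta|^2\ge2\kappa|\theta-\bar\theta|^2 .$$
Hence, for every unit vector $\mathbf e$,
$$G_m(\vartheta_0+h\mathbf e)+G_m(\vartheta_0-h\mathbf e)-2G_m(\vartheta_0)\ge\tfrac72\kappa h^2 .$$
So $\partial_{\mathbf e}^2G_m\ge\frac72\kappa$ somewhere in $D_0$. By Lemma 5 for the core $D^*$, the oscillation of $\partial_{\mathbf e}^2G_m$ on $2D_0$ is at most $CN\ell^{5(b_0+1)}h\le\kappa/2$. Therefore $D^2G_{6\ell}\ge3\kappa$ on $2D_0$.

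**Step 4: induction.** From now on we work with a critical $f$ sufficiently $C^2$-close to $g$. It has the following properties.

- Windows avoiding $D_0$ have $\delta\ge\ell^{-b}$. Indeed, by Lemma 1(a) they carry sequences of margin $c\ell^{-2b_1}$ for $g$, and half of this margin survives for $f$.
- Such windows of length $\ell$ have $T\ge\ell^{3/4}$, by continuity.
- $D^2G_{6\ell}\ge2\kappa$ on $2D_0$, by continuity.

Put $\ell_j=\ell^{2^j}$, $\gamma_0=\ell^{-1/4}$ and $\gamma_{j+1}=\gamma_j(1-\ell_j^{-1/3})$. Then $\gamma_j\ge\gamma_0/2\ge\ell_j^{-1/2}$. We construct balls $D_j=B(\vartheta_j,\ell_j^{-a})$ with $\vartheta_{j+1}\in D_j$, such that $D_j$ is an $(\ell_j,b)$-core and windows of length $\ell_j$ avoiding $D_j$ have $T\ge\gamma_j\ell_j$. The balls $2D_j$ are then nested. By (1), two visits of an orbit to $2D_j$ are more than $\ell_j^4$ steps apart.

Suppose $D_0,\dots,D_j$ are constructed. We claim that
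$$D^2G_m\ge\kappa\quad\text{on }2D_j\qquad\text{for }6\ell\le m\le6\ell_{j+1}.\tag{7}$$
Apply Lemma 5 at each level $i\le j$ with $\theta=\tilde\theta\in2D_j$, and add the errors. This gives
$$|H_m[F]-H_{6\ell}[F]|\le e^{-\ell^{1/3}}\|F\|_{\rm Lip}.$$
In particular $H_m[\mathrm{Id}]\le C\ell^{3b+3}$. Writing $D^2f=D^2g+D^2(f-g)$ and using (3), we obtain
$$|\partial_{\mathbf e}^2G_m-\partial_{\mathbf e}^2G_{6\ell}|\le CNe^{-\ell^{1/3}}+C\ell^{3b+3}\|f-g\|_2\le\kappa .$$
The closeness required of $f$ does not depend on $j$. This proves (7).

Let $\vartheta_{j+1}$ minimize $G_{6\ell_j}$ on $D_j$. By (7) and positivity, $G_{6\ell_j}(\theta)\ge\frac\kappa2|\theta-\vartheta_{j+1}|^2$ on $D_j$.

Let $I$ avoid $D_{j+1}$, and let $J\subset I$ have length at most $6\ell_j$. Either $J$ avoids $D_j$, or it has exactly one phase $\theta_k\in D_j$. In the second case $\Delta^J_k\ge G_{6\ell_j}(\theta_k)\ge\frac\kappa2\ell_j^{-4a}$. Using Lemma 2(d), in both cases
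$$\delta(J)\ge c\kappa\,\ell_j^{-4a-b}\ge2\ell_j^{-2b}.$$
Every subwindow of length $3\ell_j$ contains one of length $\ell_j$ avoiding $D_j$, which has $T\ge\sqrt{\ell_j}$. Lemma 3 now gives $\delta(I)\ge\ell_{j+1}^{-b}$.

If $|I|=\ell_{j+1}$, split $I$ into $\ell_j$ blocks of length $\ell_j$. All but at most one avoid $D_j$. By Lemma 2(a),
$$T(I)\ge(\ell_j-1)(\gamma_j\ell_j-Cb\log\ell_j)\ge\gamma_{j+1}\ell_{j+1}.$$
This completes the induction.

**Step 5: tameness.** Let $\{\theta^*\}=\bigcap_j2D_j$. Then $D_j\subset B(\theta^*,3\ell_j^{-a})$ and $B(\theta^*,\ell_j^{-a}/2)\subset2D_j$. So (7) gives (T2).

Let $I$ and $\rho$ be as in (T1). Taking the least $j$ with $3\ell_j^{-a}<\rho$ gives $\delta(I)\ge\ell_j^{-b}\ge\rho^K$ for a suitable $K$.

If $|I|\ge\ell^2$, choose $j$ with $\ell_j^2\le|I|<\ell_j^4$. At most one phase lies in $D_j$, so a subwindow $J$ of length at least $(|I|-1)/2$ avoids $D_j$. Lemma 2(a), applied to blocks of length $\ell_j$ in $J$, gives $T(J)\ge\gamma_0|I|/20$. Applied to $J\subset I$, it gives
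$$T(I)\ge\gamma_0|I|/20-CK\log(1/\rho).$$
Increasing $K$ covers the shorter windows too, and proves (T1). ∎

## 4. Density and prevalence

Let $r\ge3$ and $s=d(r+4)$. When working in $C^2$ we use the objects defined for $r=3$.

**Lemma 7.** *For every $f\in\mathcal F^2$ and $t,N>0$, the probability that $f+tW_X$ fails $Q(N)$ is at most $C/(tN)$.*

*Proof.* Freeze all coefficients of $tW_X$ except the coefficient $y$ of $e_j$. Then $\mathcal M$ is a concave 1-Lipschitz function $\psi(y)$ on $\mathbb R$, so $-\psi''$ is a measure of mass at most 2.

By the Hardy–Littlewood maximal inequality, outside a set of $y$ of length $C/R$ we have $|\psi''|([y-z,y+z])\le Rz$ for all $z>0$. At such $y$,
$$\psi(y+z)\ge\psi(y)+\psi'(y)z-Rz^2\qquad(z\in\mathbb R).$$
The coefficient $y$ is uniform on an interval of length $2tj^{-r-2}$. Take $R=R_j=c_0Nj^{r+4}$ and sum the exceptional probabilities. Outside an event of probability $C/(c_0tN)$, the map $g=f+tW_X$ satisfies
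$$\mathcal M(g+ze_j)\ge\mathcal M(g)+\mu_jz-R_jz^2\qquad\text{for all }j,z,$$
with some $|\mu_j|\le1$.

Let $W=\sum z_je_j$ be smooth, so that $|z_j|\le C\|W\|_sj^{-r-4}$. Apply concavity to $W=\sum\pi_j\,(z_je_j/\pi_j)$, with weights $\pi_j$ proportional to $j^{-2}$ and summing to 1. This gives
$$\mathcal M(g+W)-\mathcal M(g)\ge\sum\mu_jz_j-\sum R_jz_j^2/\pi_j\ge\mu(W)-Cc_0N\|W\|_s^2,$$
where $\mu(W)=\sum\mu_jz_j$. Choose $c_0$ with $Cc_0\le1$.

Finally, $\mathcal M(g+zW)\le\mathcal M(g)+z\max W$ for $z>0$. Letting $z\to0$ gives $\mu(W)\le\max W$ for every smooth $W$. So $\mu$ is a probability measure. ∎

Fix $A$ as in Proposition 6. Call a critical $f$ *$N$-blocked* if every critical $g\in\mathcal K$ with $\|g-f\|_0\le N^{-1/4}$ satisfies $V(N,A)$.

**Lemma 8.** *A critical map with $\int\Delta>0$ is $N$-blocked for all large $N$.*

*Proof.* Let $\bar\Delta=\int\Delta$ and $n=\lceil6A\bar\Delta^{-1}\log N\rceil$. By Birkhoff's theorem and Lemma 4(c), there is a fixed $\theta$ such that, as $N\to\infty$,
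$$\sum_{0\le j<n}\Delta(\theta_j)\ge\bar\Delta n/2,\qquad\min_{0\le j\le n}\Delta(\theta_j)\ge N^{-o(1)}.$$
By Lemma 1(a), the two sequences $\phi^-(\theta_j)+\frac i3\Delta(\theta_j)$, $i=1,2$, have margin $N^{-o(1)}$ on $[0,n]$. They keep margin $0$ if we replace $f$ by $g$ and move the base point by at most $CN^{-\sigma}$. The resulting window therefore has $T\ge\bar\Delta n/6\ge A\log N$ for $g$. The first half of every window of length $N$ contains such a base point. ∎

**Lemma 9.** *Let $f$ be $N$-blocked. Let $\tilde f\in\mathcal F^r$ satisfy $\|\tilde f-f\|_0\le CN^{-1/2}$ and $\|\tilde f\|_3\le N/2$, and stay at a fixed positive distance from the boundary of $\mathcal K$. If $N$ is large, there is $W(\theta)$ with $\|W\|_r\le CN^{-1/2}$ such that $\tilde f+W$ is robustly tame.*

*Proof.* By Lemma 7 with $t=N^{-1/2}$, some $\tilde f+tW_X$ satisfies $Q(N)$. Subtract the constant $\mathcal M(\tilde f+tW_X)=O(N^{-1/2})$. The resulting critical map satisfies all hypotheses of Proposition 6. ∎

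**Proof of Theorem A.** The inclusion $\mathcal R\subset\mathcal N$ is part of Lemma 12 below.

(1) Let $f$ be critical with $\int\Delta>0$, and choose $\mathcal K$ containing $f$. If $r\ge3$, apply Lemmas 8 and 9 with $\tilde f=f$ and let $N\to\infty$. If $r=2$, let $\tilde f$ be a mollification at scale $N^{-1/2}$ of a $C^2$ extension of $f$. Then $\|\tilde f-f\|_0\le CN^{-1/2}$, $\|\tilde f\|_3\le CN^{1/2}$ and $\|\tilde f-f\|_2\to0$, so the same lemmas apply.

(2) Each $Q(N)$ is a $C^0$-closed condition, unaffected by adding constants. Say that $Q$ holds if $Q(N)$ holds for some $N$. Write $W_X=X_1+W'$.

By Lemma 7 and Fubini's theorem, for almost every $W'$ the set $Z$ of $\beta$ for which $f^\beta+tW'$ fails $Q$ is null. The critical parameter of the perturbed family satisfies
$$tX_1=-\mathcal M(f^{\beta_c}+tW').$$
The right side is Lipschitz in $\beta_c$, so the values of $X_1$ with $\beta_c\in Z$ form a null set. Thus the critical map almost surely satisfies $Q(N)$ for all large $N$. If the bifurcation is non-smooth, Lemma 8 and Proposition 6 show that this map is robustly tame. ∎

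**Proof of Theorem C(1).** It suffices to approximate a $C^\infty$ critical map $f$. Choose $\mathcal K$ containing $f$, and fix a small $t>0$. Let $k$ run along a sequence realizing the lower limit, and put
$$\alpha=\|k\cdot\omega\|,\qquad\eta=t|k|^{-r},\qquad L=\lfloor1/(8\alpha)\rfloor .$$
The hypothesis says that $\sqrt\eta\,L/\log|k|\to\infty$. By Lemma 1(b), uniformly over critical maps in $\mathcal K$,
$$\text{windows of length $L$ carrying a sequence of margin $\eta/4$ have }T/\log|k|\to\infty.\tag{8}$$

Fix a smooth $U:\mathbb T\to[0,1]$ equal to 1 on $[0,\frac18]$ and supported in $(-\frac1{16},\frac3{16})$. Let
$$W_1=\eta\,U(k\cdot\theta),\qquad W_2=\eta\,U(k\cdot\theta+\tfrac12).$$
Then $\|W_i\|_r\le Ct$.

We claim that $\mathcal M(f+W_i)<\eta/2$ for at least one $i$. On any window of length at most $2L$, one of the $W_i$ vanishes at all phases. If the claim failed, every such window would carry a sequence of margin $\eta/2$ for $f$. By Lemma 1(b), (8) and Lemma 3 we would get $\inf\Delta>0$, contradicting criticality.

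For this $i$, let $f_1=f+W_i-\mathcal M(f+W_i)$. This map is critical, and $f_1\ge f+\eta/2$ where $W_i=\eta$. Put $N=|k|^q$ with a fixed integer $q>4r+\tau$. For large $|k|$ we have $N\ge3/\alpha$, $N^{-1/4}\le\eta/4$ and $\|f_1\|_3\le N/2$.

Every window of length $N$ contains a window of length $L$ with $W_i=\eta$ at all phases. There, an orbit of $f$ has margin $\eta/4$ for every $g$ with $\|g-f_1\|_0\le N^{-1/4}$. By (8), $f_1$ is $N$-blocked for large $|k|$. Lemma 9 gives a robustly tame map within $Ct+CN^{-1/2}$ of $f$ in $C^r$. ∎

## 5. Proof of Theorem B

Let $f=f^{\beta_c}$ be tame. Constants may now depend on the family.

### Preliminary estimates

The *weights* of an orbit $x$ are defined by
$$w_{-1}=1,\qquad w_{n-1}=w_nf_n'(x_n).$$
For $0<\rho\le\frac12$ and $p\ge1$, call a possibly infinite window $I\ni0$ *$(\rho,p)$-tempered* if its phases satisfy $|\theta_n-\theta^*|\ge\rho(1+|n|)^{-p}$.

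**Lemma 10.** *For such a window and $n\in I$, with constants depending also on $p$:*

1. $0\le\Delta_0^{I\cap[-m,m]}-\Delta_0^I\le\rho^{-C}e^{-cm}$;
2. $\Delta^I_n\ge(\rho/(1+|n|))^C$;
3. *the sum of $\Delta_j^I$ over $j$ between $0$ and $n$ is at least $c|n|-C\log(1/\rho)$;*
4. *the weights of $u^I$ at negative times, and of $v^I$ at positive times, are at most $\rho^{-C}e^{-c|n|}$.*

*Proof.* By Lemma 2(b), its mirror version and (T1), passing from $m$ to $m+1$ changes $\Delta_0^{I\cap[-m,m]}$ by at most $\rho^{-C}e^{-cm}$. Summing gives (1).

By (T1), $\Delta_0^{I\cap[-m,m]}\ge\rho^K(1+m)^{-pK}$. Taking $m$ to be a large multiple of $\log(1/\rho)$ in (1) gives (2) for $n=0$. Moving the origin to $n$ replaces $\rho$ by $\rho(1+|n|)^{-p}$, which gives (2) in general.

Now (3) follows from Lemma 2(a) and (T1), and (4) from Lemma 2(c). ∎

Put $U_m=B(\theta^*,m^{-K-\tau-1})$. For large $m$, a window of length at most $m$ has at most one phase in $U_m$.

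**Lemma 11.** *We have $\Delta(\theta^*)=0$ and $G_m(\theta^*)\le Ce^{-cm}$. The unique orbit $x^*$ in $\Lambda$ over $\theta^*$ has weights $w_n\le Ce^{-c|n|}$.*

*Proof.* Suppose $\Delta(\theta^*)>0$. By (T2), $G_m$ is convex on $B(\theta^*,m^{-K})$, and its values lie in $[0,1]$. So it is $Cm^K$-Lipschitz on $U_m$, and $G_m\ge\Delta(\theta^*)/2$ there for large $m$.

By (T1) and Lemma 2(d), every window of length at most $m$ then has $\delta\ge m^{-C}$. Take $m$ divisible by 6. Every window of length $m/2$ contains one of length $m/6$ avoiding $U_m$, which has $T\ge\gamma m/6-C\log m$. Lemma 3 gives $\inf\Delta>0$, a contradiction.

By (1), the windows $(-\infty,0]$ and $[1,\infty)$ based at $\theta^*$ are tempered about their endpoints. Lemma 10(1),(4) give the remaining claims. ∎

This proves **Theorem B(1)**.

**Lemma 12.** *We have $\mathrm{Leb}\{\Delta<t\}\le Ct^{d/2}$. In particular the bifurcation is non-smooth.*

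*Proof.* The window $\mathbb Z$ is $(\rho,2)$-tempered for all $\theta$ outside a set of measure $C\rho^d$. It suffices to prove $\Delta(\theta)\ge c\rho^2$ for these $\theta$ and small $\rho$.

Choose $m\asymp\log(1/\rho)$ so that $G_m(\theta)-\Delta(\theta)\le\rho^3$ and $G_{2m}(\theta^*)\le\rho^3$. Let $I=[-m,m]$. We must show $\Delta_0^I\ge c\rho^2$. If $I$ avoids $U_{2m}$, then (T1) gives $\Delta^I_0\ge m^{-C}$, which is enough.

Otherwise let $\theta_k\in U_{2m}$ be a phase. Apply (T2) on the segment from $\theta^*$ to $\theta_k$, using $G_{2m}\ge0$ at its midpoint. This gives
$$\Delta^I_k\ge G_{2m}(\theta_k)\ge\tfrac\gamma4|\theta_k-\theta^*|^2-G_{2m}(\theta^*)\ge c\rho^2(1+|k|)^{-4}.$$
If $k=0$ we are done. Suppose $k<0$; the case $k>0$ is symmetric. By (1), the window $[k+1,m]$ is $(c,\tau)$-tempered about its left endpoint. Lemma 2(b) and Lemma 10(2),(3) give
$$\Delta_0^I\ge c|k|^{-C}\min\{1,\ \Delta^I_{k+1}e^{c|k|}\}\ge c\rho^2,$$
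where we used $|k|\le m$. ∎

### Minimality

**Claim.** For every $\theta$ there are radii $\varrho\to0$ such that $\phi^+=\phi^+(\theta)+o(1)$ on a subset of $B(\theta,\varrho)$ of relative measure $1-o(1)$. The same holds for $\phi^-$.

By (1), one of the windows $[-n^3,-n]$ and $[-n^9,-n^3]$ has all its phases at distance at least $cn^{-9\tau}$ from $\theta^*$. So $[-n^3,-n]$ has this property for infinitely many $n$. For these $n$ put $\varrho=\exp(-n^{5/2})$. The property persists, with $c/2$, for all base points $\tilde\theta\in B(\theta,\varrho)$.

Write $\phi_m^+=u_0^{[-m,0]}$. Apply Lemma 2(b) and (T1) up to time $-n$. The last $n$ steps expand distances by at most $e^{Cn}$. We obtain
$$0\le(\phi^+_{n^2}-\phi^+_{n^3})(\tilde\theta)\le e^{Cn-cn^2},\qquad0\le(\phi^+_{n^3}-\phi^+)(\tilde\theta)\le\frac{e^{Cn-cn^3}}{\Delta(\tilde\theta-n^3\omega)} .$$
By Lemma 12, the denominator is at least $\varrho^4$ outside a set of measure $C\varrho^{2d}$. Also $\phi^+_{n^2}$ oscillates by at most $e^{Cn^2}\varrho$ on the ball, and $\phi^+_{n^2}(\theta)\to\phi^+(\theta)$. This proves the claim; the proof for $\phi^-$ is symmetric.

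Let $Y=\operatorname{supp}\nu^+\cup\operatorname{supp}\nu^-$. By the claim, $Y$ contains both graphs. We show that $Y=\Lambda$.

Let $\phi^-(\theta)<y<\phi^+(\theta)$. Choose $\theta'$ near $\theta$ on the rotation orbit of $\theta^*$, so that $\phi^+(\theta')=\phi^-(\theta')$. If this common value is $y$, then $(\theta',y)\in Y$. Suppose it is less than $y$; otherwise argue with $\phi^-$.

Since $\phi^+$ is upper semicontinuous, the set $\{\phi^+\ge y\}$ is closed. Let $\theta''$ be a point of it nearest to $\theta'$. Then $\phi^+<y$ on an open ball with $\theta''$ on its boundary. This ball has density $\frac12$ at $\theta''$, so the claim forces $\phi^+(\theta'')=y$. Thus $(\theta'',y)\in Y$ and $|\theta''-\theta|\le2|\theta'-\theta|$. Letting $\theta'\to\theta$ gives $(\theta,y)\in Y$.

Every nonempty compact invariant subset of $\Lambda$ projects onto $\mathbb T^d$, so it contains the orbit $x^*$. By Lemma 11, limits of the forward empirical measures of $x^*$ have $\int\log f'>0$, and limits of the backward ones have $\int\log f'<0$. By Lemma 4, the set therefore supports both $\nu^-$ and $\nu^+$. So it contains $Y=\Lambda$. This proves **Theorem B(2)**.

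### Dimensions

The closure of each graph is $\Lambda$, which has positive volume. So the box dimension is $d+1$.

Let $E$ be the set of $\theta$ for which the window $\mathbb Z$ is not tempered for any $(\rho,p)$. Apart from a countable set, $E$ lies in $\limsup_nB(\theta^*-n\omega,|n|^{-p})$ for every $p$. Hence $\dim_HE=0$, and the part of the graph over $E$ has dimension at most $1\le d$.

For $\theta\notin E$, the weights of the orbit $\phi^+(\theta_n)$ have $\Sigma(\theta)=\sum_{n<0}w_n<\infty$, by Lemma 10(4). By concavity, $z_n=\phi^+(\tilde\theta_n)-\phi^+(\theta_n)$ satisfies
$$w_nz_{n+1}\le w_{n-1}z_n+Cw_n|\tilde\theta-\theta| .$$
Summing gives $\phi^+(\tilde\theta)-\phi^+(\theta)\le C\Sigma(\theta)|\tilde\theta-\theta|$. So $\phi^+$ is Lipschitz on each set $\{\Sigma\le R\}$, and its graph has Hausdorff dimension at most $d$. Projection onto $\mathbb T^d$ gives the reverse inequality. The graph $\phi^-$ is symmetric. This proves **Theorem B(3)**.

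### The linear law

Let $q=-\partial_\beta f^\beta|_{\beta=\beta_c}>0$. For a full orbit $x$ of $f$, put
$$\Gamma(x)=\sum_{n\in\mathbb Z}w_n\,q(\theta_n,x_n).$$
Let $\Gamma_*$ be the infimum of $\Gamma$ over all base points and orbits. Then $\Gamma_*\ge\min q>0$, and $\Gamma_*<\infty$ by Lemma 11. We show that $\min\Delta_\beta/\varepsilon\to\Gamma_*$.

Let $y$ be an orbit of $f^\beta$ with the same base point as $x$, and let $z=y-x$. Concavity gives
$$f_n'(y_n)z_n+h_n\le z_{n+1}\le f_n'(x_n)z_n+h_n,\tag{9}$$
where $h_n=(f^\beta-f)(\theta_n,y_n)=\varepsilon(q(\theta_n,y_n)+o(1))$ uniformly. We use (9) with the orbit $\phi^+_\beta(\theta_n)$ for the steps $n<0$, and with the orbit $\phi_\beta^-(\theta_n)$ for the steps $n\ge0$.

Suppose $\Gamma(x)<\infty$. Multiply the right inequality by $w_n$ and sum, to get $\Delta_\beta(\theta)\le\sum w_nh_n=O(\varepsilon)$. Hence $y_n\to x_n$ for each $n$. Dominated convergence gives $\limsup\Delta_\beta(\theta)/\varepsilon\le\Gamma(x)$.

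For the lower bound, use the left inequality and the weights $\tilde w_n$ formed from $f_n'(y_n)$. Since $\phi^-_\beta(\theta_n)\le x_n\le\phi^+_\beta(\theta_n)$, the boundary terms can be dropped. For all $\theta$ and $R$ we get
$$\Delta_\beta(\theta)\ge\sum_{|n|\le R}\tilde w_nh_n .$$
Choose $\theta$ minimizing $\Delta_\beta$, along a sequence of parameters realizing the lower limit. Since $\Delta_\beta(\theta)\to0$, along a subsequence the two half-orbits converge to one full orbit of $f$. Letting $R\to\infty$ afterwards gives $\liminf\min\Delta_\beta/\varepsilon\ge\Gamma_*$. This proves **Theorem B(4)**.

### The Lyapunov exponent

Taylor's formula and $f''\le-c$ give, for all $t\in\mathbb R^d$ and $y\in[0,1]$,
$$f^\beta(\theta_n^*+t,y)-x^*_{n+1}\le f'(\theta_n^*,x_n^*)(y-x_n^*)+t\cdot\partial_\theta f(\theta_n^*,x_n^*)+C(|t|^2+\varepsilon).$$
The mixed second-order term has been absorbed by $-c(y-x_n^*)^2$. Summing with the weights of $x^*$ as above, we get
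$$0\le\Delta_\beta(\theta^*+t)\le t\cdot\mathbf a+C(|t|^2+\varepsilon)$$
for a fixed vector $\mathbf a$. Taking $\varepsilon=0$ and $t$ small forces $\mathbf a=0$.

Let $D=\phi^+_\beta-\phi^-$. Then
$$D\ge\Delta+c\varepsilon,\qquad D(\theta^*+t)\le C(|t|^2+\varepsilon).\tag{10}$$
Let $S$ and $\tilde S$ be the secant slopes of $f(\theta,\cdot)$ on $[\phi^-,\phi^+]$ and $[\phi^-,\phi_\beta^+]$. Then $\Delta(\theta+\omega)=S\Delta(\theta)$ and $D(\theta+\omega)=\tilde SD(\theta)+h(\theta)$, with $h\asymp\varepsilon$.

By Lemma 4(c), $\int\log S=0$. Also $\log D$ is bounded. Therefore
$$\int\log\frac S{\tilde S}=\int\log\Big(1+\frac h{\tilde SD}\Big)\asymp\varepsilon\int\frac1D .$$
By (2), the left side is $\asymp\int(\phi^+_\beta-\phi^+)$. By (10) and Lemma 12, the right side is $\asymp\varepsilon^{1/2}$ for $d=1$, $\asymp\varepsilon\log(1/\varepsilon)$ for $d=2$, and $\asymp\varepsilon$ for $d\ge3$. Finally,
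$$\lambda^+_{\beta_c}-\lambda_\beta^+=\int\log\frac{f'(\theta,\phi^+)}{f'(\theta,\phi^+_\beta)}\,d\theta+O(\varepsilon),$$
and this integral is $\asymp\int(\phi^+_\beta-\phi^+)$. This proves **Theorem B(5)**. ∎

## 6. Proof of Theorem C(2)

Let $r>2\tau$; note that $\tau\ge d\ge1$. Let $f_*\in\mathcal F^r$ be real analytic and independent of $\theta$, with $f_*(x_*)=x_*$ and $f_*'(x_*)=1$. An example is $f_*(x)=x-\frac12(x-\frac12)^2$, the critical map of the family $f_*-(\beta-\frac12)/10$. It suffices to show that every critical $f$ with $\|f-f_*\|_r\le\epsilon$ has $\Delta=0$ a.e., if $\epsilon$ is small.

We use Moser's scheme and two classical facts. Put $\sigma_j=2^{-j}$.

*Analytic smoothing* (see [S]). Extend $f-f_*$ to $\mathbb T^d\times\mathbb R$ with $C^r$ norm $O(\epsilon)$. It is the $C^2$ limit of real entire functions $h_j$, periodic in $\theta$, with $h_0=0$ and
$$|\partial^\alpha(h_{j+1}-h_j)|\le C\epsilon\,\sigma_j^{r-|\alpha|}\qquad\text{for }|\alpha|\le2,\ |\mathrm{Im}(\theta,x)|\le\sigma_j .$$

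*Rüssmann's estimate* (see [R, LGJV]). If $p$ has mean zero and is analytic and bounded on $|\mathrm{Im}\,\theta|<\sigma$, then $\chi(\theta+\omega)-\chi(\theta)=p(\theta)$ has a mean-zero solution with $|\chi|\le C(\sigma-\sigma')^{-\tau}\sup|p|$ on $|\mathrm{Im}\,\theta|<\sigma'$.

Let $F_j=f_*+h_j$. We construct real numbers $t_j$ and real analytic functions $\varphi_j,\psi_j$ on $|\mathrm{Im}\,\theta|<\sigma_j$ such that:

- the error $E_j=F_j(\theta,\varphi_j)-t_j-\varphi_j(\theta+\omega)$ satisfies $|E_j|\le\epsilon\sigma_j^r$;
- $F_j'(\theta,\varphi_j)=\exp(\psi_j(\theta+\omega)-\psi_j(\theta))$;
- $|\varphi_j-x_*|$, $|D\varphi_j|$ and $|\psi_j|$ are at most $\sqrt\epsilon$.

The last bounds keep all compositions within the domains above. Start with $\varphi_0=x_*$ and $\psi_0=t_0=0$.

Given step $j$, write $\sigma=\sigma_j$. Replacing $F_j$ by $F_{j+1}$ in $E_j$ gives an error $\tilde E=O(\epsilon\sigma^r)$. Choose a real $t=O(\epsilon\sigma^r)$ so that $e^{-\psi_j(\theta+\omega)}(\tilde E-t)$ has mean zero. Solve
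$$\chi(\theta+\omega)-\chi(\theta)=e^{-\psi_j(\theta+\omega)}(\tilde E-t),$$
with $\chi=O(\epsilon\sigma^{r-\tau})$ on the strip of width $3\sigma/4$. Put
$$t_{j+1}=t_j+t,\qquad\varphi_{j+1}=\varphi_j+e^{\psi_j}(\chi+z),$$
where the real constant $z$ is chosen so that $\int\log F_{j+1}'(\theta,\varphi_{j+1})\,d\theta=0$. This integral is $O(\epsilon\sigma^{r-\tau})$ at $z=0$, and its $z$-derivative is at most $-c$. So $z$ exists and is $O(\epsilon\sigma^{r-\tau})$.

The correction solves the linearized invariance equation for every $z$. Hence
$$|E_{j+1}|\le C\epsilon^2(\sigma^{2r-\tau-1}+\sigma^{2r-2\tau})\le\epsilon\,\sigma_{j+1}^r .$$
The function $\log F_{j+1}'(\theta,\varphi_{j+1})-\log F_j'(\theta,\varphi_j)$ has mean zero and is $O(\epsilon\sigma^{r-\tau})$. Rüssmann's estimate gives $\psi_{j+1}$ with $\psi_{j+1}-\psi_j=O(\epsilon\sigma^{r-2\tau})$ on the strip of width $\sigma/2$. Cauchy's estimate gives $D(\varphi_{j+1}-\varphi_j)=O(\epsilon\sigma^{r-\tau-1})$ there. All increments are summable, with total $O(\epsilon)$, so the induction continues.

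In the limit we obtain a continuous invariant graph of $f-t_\infty$ with exponent zero, where $t_\infty=O(\epsilon)$. By Lemma 4(b),(c), the map $f-t_\infty$ has $\Delta=0$ a.e. So it is critical. Since $f$ is critical too, $t_\infty=0$. ∎

## 7. Schrödinger operators

For $V\in C^r(\mathbb T^d,\mathbb R)$, consider
$$(H_\theta\psi)_n=-\psi_{n+1}-\psi_{n-1}+V(\theta+n\omega)\psi_n\qquad\text{on }\ell^2(\mathbb Z).$$
Let $E_0$ be the bottom of the spectrum. Let $\mathcal P^r$ be the set of $V$ with positive Lyapunov exponent at $E_0$.

**Corollary D.** *Let $r\ge2$. There is an open subset of $C^r$ that is contained in $\mathcal P^r$ and dense in it, on which:*

- *some $H_{\theta^*}$ has a positive, exponentially decaying eigenfunction at $E_0$;*
- *Theorem B holds for the projective cocycle as $E\uparrow E_0$.*

*For almost every $\omega$, the set $\mathcal P^r$ is dense in $C^r$ if and only if $r\le2d$.*

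*Proof.* For a solution of $H_\theta\psi=E\psi$, the ratios $x_n=\psi_n/\psi_{n-1}$ form an orbit of
$$f^E(\theta,x)=V(\theta)-E-1/x .$$
Fix a large compact interval of energies. For large $R$, full orbits in $[1/R,R]$ correspond exactly to positive solutions, and these exist exactly when $E\le E_0$. After affine rescaling of $x$ and $E$, we have a family in $\mathcal S^r$ with critical parameter $E_0$.

Since $(f^E)'=x^{-2}$, the Lyapunov exponent of the cocycle is $|\lambda^+|/2$. So $\mathcal P^r$ corresponds to $\mathcal N$. The weights of an orbit are $w_n=\psi_n^2/\psi_{-1}^2$, so Lemma 11 gives the eigenfunction.

Every perturbation in §4 adds a function of $\theta$, apart from the mollifications, which here need only be applied to $V$. Section 6 applies to $f_*(x)=2-1/x$. Thus the proofs of Theorems A and C stay within the class of potentials. ∎

## References

[AJ] V. Anagnostopoulou, T. Jäger, *Nonautonomous saddle-node bifurcations: random and deterministic forcing*, J. Differential Equations 253 (2012).

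[B] K. Bjerklöv, *Dynamics of the quasi-periodic Schrödinger cocycle at the lowest energy in the spectrum*, Comm. Math. Phys. 272 (2007).

[BS] K. Bjerklöv, M. Saprykina, *Universal asymptotics in hyperbolicity breakdown*, Nonlinearity 21 (2008).

[BZ] J. Bochi, Y. Zhang, *Ergodic optimization of prevalent super-continuous functions*, IMRN (2016).

[CW] C.-Q. Cheng, L. Wang, *Destruction of Lagrangian torus for positive definite Hamiltonian systems*, Geom. Funct. Anal. 23 (2013).

[DGO] M. Ding, C. Grebogi, E. Ott, *Dimensions of strange nonchaotic attractors*, Phys. Lett. A 137 (1989).

[F] G. Fuhrmann, *Non-smooth saddle-node bifurcations of forced monotone interval maps I: existence of an SNA*, arXiv:1307.0347.

[FGJ] G. Fuhrmann, M. Gröger, T. Jäger, *Non-smooth saddle-node bifurcations II: dimensions of strange attractors*, arXiv:1412.6054.

[FT] J.-L. Figueras, T. Ohlson Timoudas, *Sharp ½-Hölder continuity of the Lyapunov exponent at the bottom of the spectrum for a class of Schrödinger cocycles*, arXiv:1809.05420.

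[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[H] M. Herman, *Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2*, Comment. Math. Helv. 58 (1983).

[HL] À. Haro, R. de la Llave, *Manifolds on the verge of a hyperbolicity breakdown*, Chaos 16 (2006).

[J] T. Jäger, *The creation of strange non-chaotic attractors in non-smooth saddle-node bifurcations*, Mem. Amer. Math. Soc. 201 (2009).

[JM] S. Jitomirskaya, R. Mavi, *Dynamical bounds for quasiperiodic Schrödinger operators with rough potentials*, IMRN (2017).

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

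[M] R. Mañé, *Generic properties and problems of minimizing measures of Lagrangian systems*, Nonlinearity 9 (1996).

[Mo] I. D. Morris, *Prevalent uniqueness in ergodic optimisation*, arXiv:2003.08762.

[R] H. Rüssmann, *On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus*, Lecture Notes in Physics 38 (1975).

[S] D. Salamon, *The Kolmogorov–Arnold–Moser theorem*, Math. Phys. Electron. J. 10 (2004).

[T] T. Ohlson Timoudas, *Asymptotic laws for a class of quasi-periodic Schrödinger cocycles at the lowest energy of the spectrum*, arXiv:1809.05418.

[WY] Y. Wang, J. You, *Quasi-periodic Schrödinger cocycles with positive Lyapunov exponent are not open in the smooth topology*, arXiv:1501.05380.
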